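# Energy cascade, isotropy and condensation for the two-dimensional 4-wave kinetic equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 4-wave kinetic equation of the cubic Schrödinger equation in the plane, with an arbitrary compactly supported source and a damping of size $\nu$. No symmetry or smallness is assumed of the source or the data. We prove that, in long-time average and as $\nu\to0$, the spectrum in the inertial range becomes isotropic and equals $\nu^{1/2}(\log\frac1\nu)^{1/2+o(1)}|k|^{-2}$. This is the logarithmically corrected Kolmogorov–Zakharov spectrum predicted by Malkin. We also prove that the mass gathers in exponentially small discs. The results hold for classical solutions as long as they exist, and for all times for a conservative regularization acting only at large amplitudes, uniformly in its threshold.

## 1. Introduction

Wave turbulence theory, which goes back to Peierls, Hasselmann and Zakharov, describes weakly nonlinear waves by kinetic equations; see [15, 20]. Its central prediction is universality. Between the scales of forcing and dissipation, the spectrum should forget the shape of the source and follow a power law, the Kolmogorov–Zakharov spectrum.

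We prove this for the equation

$$\partial_tf=\mathfrak C[f]+S-\nu(1+|k|^2)^sf,\qquad f(0,k)=f_0(k),\qquad k\in\mathbb R^2,\tag{1}$$

$$\mathfrak C[f]=\frac2\pi\iiint dk_1dk_2dk_3\,\delta(k+k_1-k_2-k_3)\,\delta(\omega+\omega_1-\omega_2-\omega_3)\,[f_2f_3(f_1+f)-ff_1(f_2+f_3)].$$

Here $\omega=|k|^2$, a subscript $i$ denotes evaluation at $k_i$, and $2/\pi$ is a normalization.

In the plane, the formal spectrum $|k|^{-2}$ of the energy cascade is also a thermal equilibrium, and so carries no flux [3]. Malkin [12] proposed that a logarithmic correction carries it. When most of the mass $\mathscr M$ lies at low wave numbers, his formula (see [6, (4)–(6)]) reduces to

$$f\approx\text{const}\cdot\Big(\frac P{\mathscr M}\ln\frac{k_d}{|k|}\Big)^{1/2}|k|^{-2},\tag{2}$$

where $P$ is the energy flux and $k_d$ the dissipation scale. Logarithmic corrections are studied numerically and asymptotically in [6, 21]. The emergence of isotropy has been observed in planar Bose gases [7].

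The rigorous theory far from equilibrium mostly concerns radial solutions in three dimensions. Escobedo and Velázquez [4, 5] proved finite-time condensation. Staffilani and Tran [17] treated general dispersion relations, and Luo and Liu [11] quasilinear kernels. Collot, Dietert and Germain [1] constructed radial steady states close to the Kolmogorov–Zakharov spectrum, and Wang [19] proved its stability under small radial perturbations. Without symmetry there is local well-posedness [8] and stability near equilibrium [13]. We refer to [18] for non-radial 3-wave equations and to [2] for the derivation of the equation in dimension at least three.

To our knowledge, Theorem 2 below is the first derivation of a cascade spectrum for a 4-wave kinetic equation from arbitrary anisotropic forcing. The convex test functions of [5, 17] are not available without symmetry, and we use the entropy $\int\ln f$ instead. Its production bounds the spectrum from above. The entropy injected by the source must cross every scale, and this bounds the spectrum from below. A sharp Hardy inequality makes the two bounds meet.

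We localize the entropy with the algebra of Moser's logarithmic estimate [14] and of the IMS formula [16]. Working scale by scale with growth lemmas follows [4, 17].

## 2. The Settings

We identify $\mathbb R^2$ with $\mathbb C$ and write $\log=\log_2$. We set $B_R=\{|z|<R\}$, $\mathcal A(r,R)=\{r<|z|\le R\}$ and $\varpi=2\pi\ln2=\int_{\mathcal A(1,2)}|z|^{-2}dz$. The resonant quadruples are the rectangles

$$(k,k_1,k_2,k_3)=(c,\ c+z,\ c+az,\ c+bz),\qquad a=\tfrac12(1+e^{i\varphi}),\quad b=1-a.$$

Put $x=|a|^2=1-|b|^2$ and $d\sigma=d\varphi/2\pi$. The measure $dc\,dz\,d\sigma$ is invariant under the relabelings $k\leftrightarrow k_1$, $k_2\leftrightarrow k_3$ and $(k,k_1)\leftrightarrow(k_2,k_3)$. We have $\mathfrak C=\mathfrak C_1$, where

$$\mathfrak C_\theta[f](k)=\iint\theta\,[f_2f_3(f_1+f)-ff_1(f_2+f_3)]\,dz\,d\sigma.$$

The source $S\ge0$ is bounded and compactly supported, and $s\ge0$. An *initial datum* is a positive function $f_0\in X=L^\infty\cap L^1((1+|k|^2)dk)$ with $1/f_0$ locally bounded. We set

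$$\Gamma=(1+|k|^2)^s,\quad q=2+2s,\quad \mathscr M=\int f,\quad \mathscr E=\int|k|^2f,\quad \mathscr M_q=\int|k|^qf.$$

Since classical solutions may blow up, we allow some collisions between very large amplitudes to be slowed down.

**Definition 1.** An *admissible solution* on $[0,T]$ is a function $f\ge0$, bounded in $X$, which for a.e. $k$ is absolutely continuous in $t$ and solves (1) with $\mathfrak C_\theta$ in place of $\mathfrak C$. Here $\theta(t,k,k_1,k_2,k_3)\in[0,1]$ is measurable, is invariant under the relabelings, and satisfies

$$\theta=1\quad\text{whenever}\quad\max(f_2,f_3)\le\max\big(e^t,\ \tfrac14\min(f,f_1)\big).\tag{3}$$

Classical solutions of (1) are admissible, with $\theta\equiv1$.

**Proposition 1.** *For every initial datum, $\nu\ge0$ and $\Lambda_0\ge1$, there is a global admissible solution that solves (1) itself as long as $f(t)\le\Lambda_0e^t$.*

Define the dissipation scale, the number of octaves below it, and the amplitude at scale $K$:

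$$K_\nu=\nu^{-3/(2q)},\qquad N=\log K_\nu,\qquad \tau_K(t)=\frac1\varpi\int_{\mathcal A(K/2,K)}f(t,k)\,dk.$$

**Theorem 2.** *Let $\int S>0$ and $0<\varepsilon<1/10$. There is $\nu_0(S,s,\varepsilon)>0$ such that, for $0<\nu<\nu_0$ and every initial datum, there is $T_0$ with the following property. Let $f$ be any admissible solution with this datum on $[0,T]$, $T\ge T_0$, and let $K\in[K_\nu^{\varepsilon},K_\nu^{1-\varepsilon}]$ be a power of $2$. Then:*

*(i) (Amplitude.)*

$$\nu^{1/2}N^{1/2-\varepsilon}\le\frac1T\int_0^T\tau_K\,dt\le\nu^{1/2}N^{1/2+\varepsilon}.$$

*(ii) (Isotropy and slope.)*

$$\int_0^T\!\!\int_{\mathcal A(\varepsilon K,K/\varepsilon)}\Big|f(t,k)-\frac{\tau_K(t)}{|k|^2}\Big|\,dk\,dt\le\varepsilon\int_0^T\tau_K\,dt.$$

*(iii) (Condensation.) Outside a set of times of measure $\varepsilon T$, some disc of radius $\exp(-\nu^{-3/4+\varepsilon})$ contains mass at least $(1-\varepsilon)\mathscr M(t)$.*

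**Theorem 3.** *Let $S=0$, $\nu=0$ and $f_0\ge C^{-1}e^{-C|k|^2}$ for some $C$. For each $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for large $T$, every admissible solution on $[0,T]$ has the following property. Outside a set of times of measure $\varepsilon T$, some disc of radius $\exp(-c_\varepsilon T^{1/6})$ contains mass at least $(1-\varepsilon)\mathscr M$.*

**Remark 4.** In Theorem 2 one has $\mathscr M\asymp1/\nu$ at large times, so (i) and (ii) give the law (2) up to a factor $N^{o(1)}$. The energy dissipated in an octave is $O(N(K/K_\nu)^q)$, so the range is inertial. Unlike [1, 19], we assume neither radial symmetry nor closeness to a given spectrum. Stretched exponential concentration, as in Theorem 3, is seen numerically in [10].

**Remark 5.** We do not prove global regularity for (1). For the unmodified equation the theorems apply up to the blow-up time, and in particular to all steady and time-periodic solutions in our class. For the solutions of Proposition 1 they are unconditional, with $\nu_0$ and $T_0$ independent of $\Lambda_0$. We do not determine the constant in (2), or claim that the exponent $1/6$ is optimal. The method is two-dimensional, and does not settle the non-radial version of the finite-time condensation theorem of [17].

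## 3. Entropy production and concentration

For a function $v$, write $[v]=v+v_1-v_2-v_3$. By the relabeling symmetry,

$$\int\psi\,\mathfrak C_\theta[f]\,dk=\frac14\iiint\theta\,ff_1f_2f_3\,[1/f]\,[\psi]\,dc\,dz\,d\sigma.\tag{4}$$

### 3.1. Global solutions

*Proof of Proposition 1.* Each cubic term contains both factors from one diagonal of the rectangle, and $\max(x,1-x)\ge\frac12$. Hence each is a bounded trilinear map on $X$. By (4), $\mathfrak C_\theta$ conserves mass and energy. Moreover $\mathfrak C_\theta[f]\ge-2\mathscr M\|f\|_\infty f$, so $1/f$ stays locally bounded for every admissible solution.

Let $\Lambda=\Lambda_0e^t$, $\zeta(r)=\min(1,(2-r)_+)$ and

$$\theta=\zeta(\min(\rho,\rho')),\qquad\rho=\frac{\max(f_2,f_3)}{\Lambda+\frac14\min(f,f_1)},\qquad\rho'=\frac{\max(f,f_1)}{\Lambda+\frac14\min(f_2,f_3)}.$$

Then (3) holds and $f\mapsto\mathfrak C_\theta[f_+]$ is locally Lipschitz on $X$. Duhamel's formula gives a local nonnegative solution. Its mass and energy grow at most linearly, so it remains to bound $\|f\|_\infty$.

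Suppose $\|f\|_\infty\le F$ with $F\ge8\Lambda$, and $f(k)\ge\frac34F$. Then $\rho'\ge2$, so only rectangles with $\rho<2$ contribute at $k$. If $\min(f,f_1)\ge4\Lambda$, then $f_2,f_3\le\min(f,f_1)$ and the integrand is nonpositive. Otherwise $f_2,f_3\le4\Lambda$. Therefore

$$\partial_tf(k)\le16\Lambda\mathscr MF+\|S\|_\infty.$$

Choose $F(t)\ge8\Lambda$ with $F(0)\ge2\|f_0\|_\infty$ and $\frac34F'$ larger than the right side. Then $f\le\frac34F$ persists. ∎

### 3.2. A localized entropy inequality

Let $\chi$ be radial, Lipschitz and compactly supported. Define

$$G_\chi=\frac14\iiint\theta\Big(ff_1f_2f_3[\chi/f]^2+ff_1(\chi_2-\chi_3)^2+f_2f_3(\chi-\chi_1)^2\Big)dc\,dz\,d\sigma,$$

$$W_\chi(k,k')=\frac1{\pi|k-k'|}\int_{\mathbb R}\big(\chi(\xi+iy)-\chi(\xi'+iy)\big)^2dy,$$

where $\xi,\xi'$ are the components of $k,k'$ along $k-k'$. We abbreviate $f(k)f(k')\,dk\,dk'$ to $ff'$.

**Lemma 6.** *Every admissible solution satisfies*

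$$\int_0^T\!\Big(G_\chi+\int\frac{\chi^2S}f\Big)dt\le\|\chi\|_\infty^2\mathscr M(T)-\int\chi^2\ln f_0+\int_0^T\!\Big(\nu\int\Gamma\chi^2+\iint W_\chi ff'\Big)dt.\tag{5}$$

*If $|\nabla\chi|\le\gamma/|k|$, $\chi$ is constant on $B_K$, and $\chi=0$ outside $B_{K'}$, then*

$$W_\chi\lesssim\gamma^2\min\Big(\frac{|k-k'|}K,\ 1,\ \frac{K'}{|k-k'|}\Big).\tag{6}$$

*Proof.* Take $\psi=\chi^2/f$ in (4). With $u=1/f$, and with sums over unordered pairs of vertices,

$$[u][\chi^2u]=[\chi u]^2+\sum_{\text{diagonals}}u_iu_j(\chi_i-\chi_j)^2-\sum_{\text{sides}}u_iu_j(\chi_i-\chi_j)^2.$$

The first two terms give $G_\chi$. The four sides contribute equally, so their total is at least $-\iiint ff_2(\chi_3-\chi_1)^2$. Write $az=w$ and $bz=iyw/|w|$. Then $dz\,d\sigma=dw\,dy/(\pi|w|)$, and this integral is $\iint W_\chi ff'$. Integrating $\frac d{dt}\int\chi^2\ln f$ and using $\ln f\le f$ gives (5).

For (6), bound $|\chi(\xi+iy)-\chi(\xi'+iy)|/\gamma$ in turn by $|k-k'|/\max(K,|y|)$, by $\ln(1+|k-k'|/|y|)$ and by $2\ln_+(K'/|y|)$. ∎

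The error in (5) is only quadratic in $f$ and has a bounded kernel. This is why we never need pointwise bounds on $f$.

Let $D(K)$ be the integral of $\frac14\theta ff_1f_2f_3[1/f]^2$ over the rectangles contained in $B_K$. Then $D(K)\le G_{\chi^K}$, where $\chi^K(k)=\zeta(|k|/K)$.

### 3.3. Growth lemmas

Fix a time and a center $c$. From now on put

$$u(z)=1/f(c+z),\qquad\mu=1/f(c),\qquad H=\{z:f(c+z)>e^t\},$$

$$d(z,\varphi)=\theta\,\frac{(\mu+u(z)-u(az)-u(bz))^2}{u(z)u(az)u(bz)},\qquad\mathcal D_c(r,R)=\int_{\mathcal A(r,R)}\int d\ d\sigma\,dz.$$

Then $|H|\le\mathscr Me^{-t}$ and

$$\int_{B_K}f(c)\,\mathcal D_c(0,K)\,dc\le4D(2K).\tag{7}$$

We use (3) only through two consequences: $\theta=1$ if $az,bz\notin H$, and $\theta=1$ if $u(az),u(bz)\ge4\max(\mu,u(z))$. With $H$ regarded as an arbitrary set, both are invariant under dilations and under multiplication of $f$ by a constant. When $\theta=1$,

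$$u(az)+u(bz)\ge2(\mu+u(z))\ \Longrightarrow\ d\ge1/u(z),\tag{8}$$

$$u(az),u(bz)\le\ell\ \text{ and }\ u(z)\ge4\ell\ \Longrightarrow\ d\ge1/\ell.\tag{9}$$

Call $\varphi$ *fat* if $\frac14\le x\le\frac34$. Let $\varphi_1,\varphi_2,\dots$ be independent uniform fat angles, with corresponding $a_i,b_i$. The variables $a_i$ and $b_i$ have the same law. The curve $\varphi\mapsto\ln a$ has tangent $\frac12(-\tan\frac\varphi2+i)$, so $(\varphi_1,\varphi_2)\mapsto\ln(a_1a_2)$ has nonzero Jacobian off the diagonal. Thus:

- The law of $a_1a_2$ is absolutely continuous.
- For every large even $n$, the law of $a_1\cdots a_n$ dominates a multiple of Lebesgue measure on some annulus $\mathcal A(\rho_n,16\rho_n)$, and $\rho_n\to0$.

For the second point, the law of $\ln(a_1a_2)$ dominates a multiple of Lebesgue measure on a small disc. Its convolution powers therefore do so on arbitrarily large discs.

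Fix a small absolute constant $\epsilon_0\le1$. We call $(R,\ell)$ *dense* if $|\{z\in\mathcal A(R/8,R):u(z)\le\ell\}|>\epsilon_0R^2$.

**Lemma 7.** *If $(R,\ell)$ is not dense, then*

$$\int_{\mathcal A(R/2,R)}\mathbf 1_{\mu\le u\le\ell/16}\ \frac{dz}u\lesssim\mathcal D_c(R/4,R).$$

*Proof.* Let $z_0=z$ belong to the domain of integration. Let $z_i$ be whichever of $a_iz_{i-1}$, $b_iz_{i-1}$ has the smaller value of $u$. Then $z_2\in\mathcal A(R/8,R)$, and its law is at most four times that of $a_1a_2z$. For small $\epsilon_0$, it follows that $u(z_2)>\ell\ge16u(z)$ with probability at least $\frac12$.

On this event, either $u(z_1)\ge4u(z)$, or $u(z_1)<4u(z)$ and $u(z_2)\ge4\max(\mu,u(z_1))$. The corresponding rectangle has $\theta=1$, and (8) applies to it. Hence

$$\frac1{2u(z)}\le\mathbb E\big(d(z,\varphi_1)+4d(a_1z,\varphi_2)+4d(b_1z,\varphi_2)\big).$$

Integrate in $z$. ∎

**Lemma 8.** *For $A\ge2$ there is $C_A\ge1$ such that, if $(R,\ell)$ is dense and $\ell\ge\mu$, then*

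$$|\{z\in\mathcal A(R/A,AR):u(z)>C_A\ell\}|\le C_A\big(\ell\,\mathcal D_c(R/C_A,C_AR)+|H|\big).$$

*Proof.* *Step 1: Moving inward.* Choose $n$ with $\rho=\rho_n\le1/A$, and let $U=\{u>4^n\ell\}\cap\mathcal A(\rho R,2\rho R)$. Take $z\in\mathcal A(R/8,R)$ with $u(z)\le\ell$, and put $z_i=a_1\cdots a_iz$. Then $\mathbb P(z_n\in U)\gtrsim|U|/R^2$. On this event, let $i$ be the first index with $u(z_i)>4^i\ell$. By (8),

$$1\le4^n\ell\,d(z_{i-1},\varphi_i)+\mathbf 1_H(a_iz_{i-1})+\mathbf 1_H(b_iz_{i-1}).$$

Sum over $i$, take expectations and integrate in $z$. Since $(R,\ell)$ is dense, $|U|$ obeys the required bound.

*Step 2: Moving outward.* Suppose the bound holds for $U=\{u>\ell'\}\cap\mathcal A(\rho R,r)$, where $r\ge2\rho R$. If $z\in\mathcal A(r,2r/\sqrt3)$ and $\varphi$ is fat, then $az,bz\in\mathcal A(\rho R,r)$. By (9),

$$\mathbf 1_{u(z)>4\ell'}\le\ell'd(z,\varphi)+\mathbf 1_{U\cup H}(az)+\mathbf 1_{U\cup H}(bz).$$

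Integration gives the bound for $4\ell'$ and $2r/\sqrt3$. Finitely many steps reach $r\ge AR$. ∎

Lemma 8 loses a constant at each scale. The following averages avoid this loss. Put

$$\alpha=-\log|a|,\quad\beta=-\log|b|,\quad\lambda=x\alpha+(1-x)\beta,\quad\mathsf c_\kappa=\int\frac{\lambda^2}{x(1-x)}\,d\sigma_\kappa,$$

where $\sigma_\kappa$ is the restriction of $\sigma$ to $\kappa\le x\le1-\kappa$, and $0<\kappa\le\frac14$. For bounded $g$, let $\bar g(r)$ be its mean on the circle $|z|=2^r$. Set

$$Y_g(r)=\frac1{\mathsf c_\kappa}\int\Big(x\int_{r-\alpha}^r\bar g+(1-x)\int_{r-\beta}^r\bar g\Big)\frac{\lambda\,d\sigma_\kappa}{x(1-x)}.$$

This is the mean of $g$ for a probability density of size $O_\kappa(4^{-r})$ on $\mathcal A(\sqrt\kappa\,2^r,2^r)$. Differentiating in $r$ gives

$$Y_g(r+1)-Y_g(r)=\frac1{\mathsf c_\kappa}\int_{\mathcal A(2^r,2^{r+1})}\int e_g\,\frac{\lambda\,d\sigma_\kappa}{x(1-x)}\,\frac{dz}{\varpi|z|^2},\tag{10}$$

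where $e_g=g(z)-xg(az)-(1-x)g(bz)$. We take $\epsilon_0$ so small that, for $\kappa=\frac14$, sets of probability at least $\frac12$ have area greater than $\epsilon_04^r$.

### 3.4. Estimating pairs of waves

Let $f^*(c,K)$ be the largest number such that $f(c+\cdot)\ge f^*$ on a subset of $\mathcal A(K/2,K)$ of area $\epsilon_0K^2$.

**Proposition 9.** *There is a power of two $C_1$ such that, if $R=2^j\le K=2^l$ and $|H|\le R^2/C_1$, then*

$$\int_{\mathcal A(R/2,R)}\mathbf 1_{u\ge\mu}\frac{dz}u\lesssim(l-j+1)\,\mathcal D_c(0,C_1K)+K^2f^*(c,K),\tag{11}$$

$$\iint_{R/2<|k-k'|\le R}ff'\lesssim(l-j+1)\,D(2C_1K)+\mathscr M\mathscr M_qK^{-q}.\tag{12}$$

*Proof.* Let $\tau$ be $C_1$ times the right side of (11), and let $\ell=R^2/\tau$. If $\ell<\mu$, the left side of (11) is at most $\pi\tau$. If $(R,\ell)$ is not dense, Lemma 7 bounds it by $C\tau$. We show that the remaining case is impossible for large $C_1$.

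Let $C_2$ be the constant of Lemma 8 for $A=2$. Take $\kappa=\frac14$ and put

$$Y_0=4C_2+1,\qquad G=8C_2Y_0,\qquad g=\min(\tau u/|z|^2,\,G),$$

$$\Delta_i=\tau^{-1}\mathcal D_c(2^i/C_2,C_22^i)+4^{-i}|H|.$$

By the Cauchy–Schwarz inequality, $\sum_{i=j}^l\sqrt{\Delta_i}\lesssim C_1^{-1/2}$. Lemma 8 gives $Y_g(j)\le4C_2+C\Delta_j$.

Suppose $Y_g(i)\le Y_0$. By Markov's inequality, $(2^i,2Y_04^i/\tau)$ is dense. By Lemma 8, $\tau u/|z|^2\le G$ on $\mathcal A(2^{i-1},2^{i+1})$ outside a set of area $O(4^i\Delta_i)$. Let $z\in\mathcal A(2^i,2^{i+1})$ and let $\varphi$ be fat. If $az$ and $bz$ avoid this set and $H$, then

$$(e_g)_+^2\le G^3|z|^2\,d(z,\varphi)/\tau.$$

Here we used $\mu\ge0$ and the monotonicity of $y\mapsto(y-y_0)_+^2/y$ for $y_0\ge0$. Elsewhere $e_g\le G$. Hence (10) gives

$$Y_g(i+1)-Y_g(i)\lesssim\sqrt{\Delta_i}+\Delta_i.$$

By induction, $Y_g(l)\le Y_0$ if $C_1$ is large. Then $K^2f^*\ge\tau/(2Y_0)$, which contradicts the definition of $\tau$. This proves (11).

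For (12), take as center the member of the pair at which $f$ is larger. Centers outside $B_K$ contribute at most $2\mathscr M\mathscr M_qK^{-q}$. For the others use (11), (7) and $K^2f^*\lesssim\mathscr M_qK^{-q}$. ∎

## 4. The cascade spectrum

### 4.1. Small entropy production forces isotropy

**Lemma 10.** *For every $\epsilon>0$ there is $\eta>0$ with the following property. Let $m=\int_{\mathcal A(R/2,R)}f(k)\,dk$. Suppose that $|c|\le\eta R$, $|H|\le\eta R^2$, $m\le\eta R^2f(c)$ and*

$$\mathcal D_c(\eta R,R/\eta)+\int_{\mathcal A(\eta R,R/\eta)}\mathbf 1_{u<\mu}\frac{dz}u\le\eta m.$$

*Then*

$$\int_{\mathcal A(\epsilon R,R/\epsilon)}\Big|f(c+z)-\frac m{\varpi|z|^2}\Big|\,dz\le\epsilon m.$$

*Proof.* Rescale to $R=m=1$, and suppose there are counterexamples $u_n$ with $\eta_n\to0$. Then $\mu_n\to0$.

*Step 1: Compactness.* The set $\{\mu_n\le u_n\le500/16\}$ carries mass at least $\frac12$ in $\mathcal A(\frac14,2)$ for large $n$. By Lemma 7, $(R',500)$ is dense for some $R'\in\{\frac12,1,2\}$. By Lemma 8, there is a locally bounded $V$ on $\mathbb C\setminus\{0\}$ such that $v_n=\min(u_n,V)$ equals $u_n$ outside sets of locally vanishing area.

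The integral of $d$ tends to zero, so $v_n(z)-v_n(az)-v_n(bz)\to0$ in $L^1_{\rm loc}(dz\,d\sigma_{1/4})$. Averaging twice gives $v_n(z)-4\,\mathbb E\,v_n(a_1a_2z)\to0$ in $L^1_{\rm loc}$. The second term is a multiplicative convolution with an $L^1$ density, so it is locally equicontinuous. Along a subsequence, $u_n$ therefore converges locally in measure to a continuous $v\ge0$ with

$$v(z)=v(az)+v(bz)\qquad\text{for all }z\ne0\text{ and all fat }\varphi.$$

*Step 2: The limit.* The mean $h(\omega)$ of $v$ on $|z|^2=\omega$ satisfies $h(\omega)=h(x\omega)+h((1-x)\omega)$ for $\frac14\le x\le\frac34$. Averaging in $x$ shows that $h\in C^1$. Differentiating in $x$ shows that $h'$ is constant. Hence $h(\omega)=B\omega$ with $B\ge0$.

Let $\rho^2y_j(\rho)$ be the $j$th angular Fourier coefficient of $v$ on $|z|=\rho$. Then $|y_j|\le B$ and

$$y_j(\rho)=\mathbb E\big(2x\cos(j\arg a)\,y_j(|a|\rho)\big).$$

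For $j\ne0$ we have $\mathbb E(2x|\cos(j\arg a)|)<\mathbb E(2x)=1$, so $y_j=0$. Thus $v=B|z|^2$, and $B>0$ by Fatou's lemma.

*Step 3: No mass is lost.* For any $R'$, the pair $(R',BR'^2/128)$ is not dense for large $n$. Lemma 7 and the hypothesis on $\{u<\mu\}$ then give $1/u_n\to1/v$ in $L^1_{\rm loc}(\mathbb C\setminus\{0\})$. Since $m=1$ and $c_n\to0$, we get $B=\varpi$. This is a contradiction. ∎

### 4.2. Estimates uniform in the damping

We now work in the setting of Theorem 2, with $\nu$ small. Constants may depend on $S$ and $s$.

We have $\mathscr M'\le C-\nu\mathscr M$ and $\mathscr E'=\int|k|^2S-\nu\int\Gamma|k|^2f$. Since $\Gamma$ is radially nondecreasing, for a fixed large $R$ we also have

$$(\mathscr M-\mathscr E/R^2)'\ge\tfrac12\textstyle\int S-\nu\Gamma(R)(\mathscr M-\mathscr E/R^2).$$

So there is $t_0=t_0(\nu,f_0)$ such that, for $t\ge t_0$,

$$\mathscr M\asymp1/\nu,\qquad\mathscr E\lesssim1/\nu,\qquad|H|\le4^{-1/\nu}/C_1.$$

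Write $\langle\cdot\rangle$ for the average over $[t_0,T]$. For each $\nu$ only finitely many cutoffs $\chi$ will be used. By (5) and the energy balance, for $T\ge T_0(\nu,f_0)$,

$$\Big\langle G_\chi+\int\frac{\chi^2S}f\Big\rangle\le2\nu\int\Gamma\chi^2+\Big\langle\iint W_\chi ff'\Big\rangle,\qquad\langle\mathscr M_q\rangle\lesssim\frac1\nu.\tag{13}$$

Put

$$J=\lceil N\rceil,\qquad i_1=\lceil2\log N\rceil,\qquad j_1=\lceil6\log N\rceil,\qquad m_i(t)=\int_{\mathcal A(2^{i-1},2^i)}f.$$

For a large constant $R_0$, the *core* is $\mathcal C(t)=\{c\in B_{R_0}:f(c)\ge\mathscr M/R_0^3\}$. It has mass at least $(1-C/R_0)\mathscr M$. Given $\eta>0$ and $c\in\mathcal C$, define

$$\delta_i=\mathcal D_c(\eta2^i,2^i/\eta)+\int_{\mathcal A(\eta2^i,2^i/\eta)}\mathbf 1_{u<\mu}\frac{dz}u+m_i|H|,\qquad j_1\le i\le J.$$

Call $i$ *good* for $(t,c)$ if $\delta_i\le\eta m_i$, and *bad* otherwise. For small $\nu$, Lemma 10 applies with $R=2^i$ at every good index.

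**Lemma 11.** *For small $\nu$ the following estimates hold.*

*(a) $\langle D(K)\rangle\lesssim\nu K^q$ for $K_\nu\le K\le\nu^{-3/2}$.*

*(b) $\big\langle\iint_{2^{i-1}<|k-k'|\le2^i}ff'\big\rangle\lesssim\nu^{-1/2}(J-i+1)$ for $-1/\nu\le i\le J$.*

*(c) $\langle m_i\rangle\lesssim\nu^{1/2}(J-i+1)$ for $i_1\le i\le J$, and $\langle m_i\rangle\lesssim\nu^{1/2}4^{J-i}$ for $i\ge J$.*

*(d) $\big\langle\int_{\mathcal C}f(c)\sum_{i=j_1}^J\delta_i\,dc\big\rangle\lesssim_\eta\nu^{-1/2}$.*

*(e) $\langle\int S/f\rangle\gtrsim(\langle m_{j_1}\rangle+\nu^{1/2}\log N)^{-1}$.*

*Proof.* (a) It suffices to treat powers of two $K\ge K_\nu$. For these, $\langle\mathscr M\mathscr M_q\rangle K^{-q}\lesssim\nu K^q$. Apply (13) and (6) to $\chi^K$, and fix a small $\epsilon$. Pairs with $|k-k'|\le\nu^2$ contribute $O(1)$. Pairs with $|k-k'|>\epsilon K$ contribute $O_\epsilon(\nu K^q)$, by the moment bound. For the others use (12). This gives

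$$\langle D(K)\rangle\le C_\epsilon\nu K^q+C\epsilon\log(1/\epsilon)\,\langle D(2C_1K)\rangle.$$

For $K\asymp\nu^{-3/2}$, the bound $W\lesssim1$ gives (a) directly. For small $\epsilon$, downward induction on $K$ completes the proof.

(b) Apply (12) with $K=2^J$, and note that $\nu K_\nu^q=\nu^{-1/2}$.

(c) For $i<J$, pair the annulus with the core and use (b). For $i\ge J$, use the bound on $\langle\mathscr M_q\rangle$.

(d) The first and third terms of $\delta_i$ are controlled by (7), (a) and the bound on $|H|$. For the second, exchange the roles of $c$ and $k=c+z$. Since $|\{f\ge1/\ell\}|\le(2\pi\mathscr E\ell)^{1/2}$, Lemma 7 applies at the center $k$ with $R=|k|$ and $R=2|k|$, and with $\ell$ a small multiple of $R^4/\mathscr E$. It gives

$$\int_{\mathcal C}f(c)\mathbf 1_{f(c)<f(k)}\,dc\lesssim\mathcal D_k(0,2|k|)+\mathscr E|k|^{-2}.$$

Integrate against $f(k)$ over $\mathcal A(\eta2^{j_1-1},2^{J+1}/\eta)$, and use (7), (a) and (c). Each $z$ lies in $O_\eta(1)$ of the annuli defining the $\delta_i$, so (d) follows.

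(e) Let $\Omega\subset B_{R_0}$ be a set of positive area on which $S$ is bounded below, and let $\pi r^2=|\Omega|/2$. For every $c$, the Cauchy–Schwarz inequality gives

$$\int_{\Omega\setminus(c+B_r)}f\cdot\int\frac Sf\gtrsim1.$$

Integrating against $f(c)$ over the core, we obtain $\Pi\int S/f\gtrsim1/\nu$. Here $\Pi$ is the integral of $ff'$ over the pairs in $B_{R_0}$ with $|k-k'|\ge r$.

Apply (11) with $K=2^{j_1}$. For centers in $B_{R_0}$ we have $K^2f^*\lesssim m_{j_1}$, so

$$\langle\Pi\rangle\lesssim j_1\nu^{-1/2}+\nu^{-1}\langle m_{j_1}\rangle.$$

Jensen's inequality gives (e). ∎

### 4.3. A Hardy inequality

**Proposition 12.** *Let $0<p<\frac14$. There is $n_*$ such that the following holds for small $\nu$. Let $j,l,L,n$ be integers with $j_1\le j<l$, $L\ge1$, $l+L\le J$ and $n_*\le n\le N$. Put $n_i=n+l-i$. Then*

$$n_j^{2p}\,\nu\Big\langle\int\frac Sf\Big\rangle+n_j^{2p-1}\langle m_j\rangle\lesssim_p\mathcal R,\tag{14}$$

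*where*

$$\mathcal R=n^{2p-1}\Big(\langle m_l\rangle+\nu^{1/2}\frac{n+J-l}n\Big)+n^{2p}\Big(\nu^22^{q(l+L)}+\frac1{L^2}\sum_{i>i_1}\min(2^{i-l},1,2^{l+L-i})\langle m_i\rangle\Big).$$

*Proof.* We write $o(1)$ for quantities that become arbitrarily small when we choose, in this order, $\kappa$ small, $R_0$ large, $\eta$ small, $n_*$ large and $\nu$ small. Constants $C$ may depend on $p,\kappa,R_0,\eta$.

Let $\chi=\chi^\flat+\chi^\sharp$, where

$$\chi^\flat=(n+l-r)^p-n^p,\qquad\chi^\sharp=n^p\min\Big(1,\frac{(l+L-\log|k|)_+}L\Big),$$

and $r$ is the point of $[j,l]$ nearest to $\log|k|$. Thus $\chi=n_j^p$ on the support of $S$, and $\chi(2^i)=n_i^p$ for $j\le i\le l$. Put $\gamma_i=pn_i^{p-1}$. By Lemma 11(c),

$$\gamma_i^2\langle m_i\rangle\lesssim\gamma_i^2\nu^{1/2}(J-i+1)\lesssim\mathcal R\qquad(j\le i\le l).\tag{15}$$

*Step 1: The right side of (13).* By (6), $W_\chi\lesssim N\min(1,2^{-j_1}|k-k'|)$. Pairs with both members in $B_{2^{i_1}}$ contribute $O(\nu^{-1/2}N^{-2})$, by Lemma 11(b). The mass outside this disc is always $O(\nu^{-1}N^{-4})$, and on average $O(\nu^{1/2}N^2)$. So pairs with both members outside contribute $O(\nu^{-1/2}N^{-1})$. Both contributions are $O(\mathcal R/\nu)$, and so is $\nu\int\Gamma\chi^2$.

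Now let $|k|\le2^{i_1}$ and $k'\in\mathcal A(2^{i-1},2^i)$ with $i>i_1$. We have

$$W_\chi\le(1+\kappa)W_{\chi^\flat}+(1+\kappa^{-1})W_{\chi^\sharp}.$$

By (6), the second term contributes $O(\mathcal R/\nu)$. For $j\le h\le l$, the derivative of $\chi^\flat$ with respect to $r=\log|\cdot|$ is at most $\gamma_h(1+|r-h|/n)$ in size. The proof of (6) therefore gives $W_{\chi^\flat}\lesssim2^{i-j}\gamma_j^2$ for $i\le j$, and $W_{\chi^\flat}\lesssim2^{l-i}\gamma_l^2$ for $i\ge l$. These indices contribute $O(\mathcal R/\nu)$, by Lemma 11(c) and (15).

For $j<i<l$, monotonicity of $\chi^\flat$ and the same derivative bound give

$$W_{\chi^\flat}\le\frac{1+o(1)}\pi\int_{\mathbb R}\Big(\chi^\flat(|k'|y)-\chi^\flat\big(|k'|\sqrt{1+y^2}\big)\Big)^2dy\le(\mathsf a+o(1))\gamma_i^2.$$

The substitution $y=\tan(\varphi/2)$ identifies the constant:

$$\mathsf a=\frac1\pi\int_{\mathbb R}\log^2\sqrt{1+y^{-2}}\,dy=\int\frac{\beta^2}x\,d\sigma=\int\frac{\alpha^2}{1-x}\,d\sigma.$$

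Put $\Sigma=\sum_{j<i<l}n_i^{2p-2}m_i$. Then (13) becomes

$$\Big\langle G_\chi+n_j^{2p}\int\frac Sf\Big\rangle\le(2\mathsf ap^2+o(1))\langle\mathscr M\Sigma\rangle+C\mathcal R/\nu.\tag{16}$$

*Step 2: Rectangles with a vertex in the core.* If $c\in\mathcal C$, $|z|>2^j$ and $\kappa\le x\le1-\kappa$, the other three vertices lie outside $\mathcal C$. By relabeling,

$$G_\chi\ge\int_{\mathcal C}f(c)\sum_{i=j}^{l-1}(P_i+Q_i)\,dc.\tag{17}$$

Here, with $z$ integrated over $\mathcal A(2^i,2^{i+1})$,

$$P_i=\iint\frac{\theta\,[\chi/f]^2}{u(z)u(az)u(bz)}\,d\sigma_\kappa dz,\qquad Q_i=\iint\frac{\theta\,(\chi_2-\chi_3)^2}{u(z)}\,d\sigma_\kappa dz.$$

Let $\mathsf b_\kappa=\int(\alpha-\beta)^2d\sigma_\kappa$. For $j+\log\frac1\kappa\le i<l$ we claim

$$Q_i\ge(\mathsf b_\kappa-o(1))\gamma_i^2m_i-C\gamma_i^2\delta_i.\tag{18}$$

For bad $i$ this is trivial. For good $i$ it follows from Lemma 10, because $|\chi_2-\chi_3|=\gamma_i(|\alpha-\beta|+o(1))$, and $\theta=1$ unless $az$ or $bz$ lies in $H$.

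*Step 3: A sharp bound for one octave.* Fix $t$ and $c\in\mathcal C$. For a good index $i\le l$, put

$$\hat g(z)=\frac{m_i}{\varpi n_i^p}\,\frac{\chi(c+z)u(z)}{|z|^2},\qquad z\in\mathcal A\big(\sqrt\kappa\,2^i,\min(2^{i+1},2^l)\big).$$

By Lemma 10, $\hat g=1+o(1)$ outside a set of area $o(1)4^i$. In particular $(2^i,2\varpi4^i/m_i)$ is dense. By Lemma 8 there is $G\ge4$, depending only on $\kappa$, such that

$$|\{\hat g>G/2\}|+|H|\le C4^i\delta_i/m_i.\tag{19}$$

Let $g=\min(\hat g,G)$, and define $Z_i=m_in_i^{-p}/Y_g(i)$. Then $Z_i=(1+o(1))m_in_i^{-p}$. For bad $i$ put $Z_i=0$. We claim that, for $j\le i<l$,

$$Z_i-Z_{i+1}\le(1+o(1))\,n_i^{-2p}\sqrt{m_iP_i/\mathsf c_\kappa}+Cn_i^{-p}(\delta_i+\delta_{i+1}).\tag{20}$$

This is trivial for bad $i$. For good $i$, Lemma 10 gives $m_{i+1}=(1+o(1))m_i$. This proves (20) when $i+1$ is bad.

Suppose both indices are good. If $az,bz$ avoid the sets in (19), then, as in Proposition 9, the integrand of $P_i$ is at least

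$$(1-o(1))\,\frac{n_i^{2p}m_i}{\varpi|z|^2}\cdot\frac{(e_g)_+^2}{x(1-x)\,g(z)g(az)g(bz)}.$$

Since $g\le G$ and $g$ is close to $1$ in measure,

$$\iint g(z)g(az)g(bz)\,\frac{\lambda^2d\sigma_\kappa}{x(1-x)}\frac{dz}{\varpi|z|^2}=(1+o(1))\,\mathsf c_\kappa.$$

The Cauchy–Schwarz inequality in (10), together with (19), now gives

$$Y_g(i+1)-Y_g(i)\le(1+o(1))\sqrt{\frac{P_i}{\mathsf c_\kappa n_i^{2p}m_i}}+C\frac{\delta_i}{m_i}.$$

The function $\hat g$ of index $i+1$ is a constant multiple $1+o(1)$ of the present one. Hence

$$Z_{i+1}=m_in_i^{-p}/Y_{\min(\hat g,G')}(i+1),\qquad G'=(1+o(1))G.$$

By (19), replacing $G'$ by $G$ changes this average by at most $C\delta_i/m_i$. All these averages equal $1+o(1)$, so (20) follows.

*Step 4: Summation.* Multiply (20) by $w_i=2\mathsf c_\kappa(1-3p)n_i^{3p-1}$. By Young's inequality,

$$w_i(Z_i-Z_{i+1})\le P_i+(1+o(1))\,\mathsf c_\kappa(1-3p)^2n_i^{2p-2}m_i+Cn^{2p-1}(\delta_i+\delta_{i+1}).$$

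Sum by parts, using

$$w_i-w_{i-1}=(2+o(1))\,\mathsf c_\kappa(1-3p)^2n_i^{3p-2},\qquad(1-o(1))m_i-C\delta_i\le n_i^pZ_i\le2m_i.$$

We obtain

$$\sum_{i=j}^{l-1}P_i\ge\frac{\mathsf c_\kappa}4\,n_j^{2p-1}m_j+\big(\mathsf c_\kappa(1-3p)^2-o(1)\big)\Sigma-Cn^{2p-1}\Big(m_l+\sum_{i=j}^l\delta_i\Big).\tag{21}$$

Insert (18) and (21) in (17), and compare with (16). The terms $\delta_i$ cost $O(\mathcal R/\nu)$ by Lemma 11(d). So do the indices omitted from (18), by (15). Since the core has mass $(1-o(1))\mathscr M$,

$$n_j^{2p}\Big\langle\int\frac Sf\Big\rangle+\frac{\mathsf c_\kappa}8n_j^{2p-1}\langle\mathscr Mm_j\rangle+\big(\mathsf c_\kappa(1-3p)^2+(\mathsf b_\kappa-2\mathsf a)p^2-o(1)\big)\langle\mathscr M\Sigma\rangle\le C\mathcal R/\nu.$$

The three constants are linked by the identity

$$\frac{\alpha^2}{1-x}+\frac{\beta^2}x-(\alpha-\beta)^2=\frac{\lambda^2}{x(1-x)}.$$

It shows that $\mathsf c_\kappa$ and $2\mathsf a-\mathsf b_\kappa$ have the same limit $\mathsf c_0\in(0,\infty)$ as $\kappa\to0$. The coefficient of $\langle\mathscr M\Sigma\rangle$ is therefore $\mathsf c_0(1-2p)(1-4p)-o(1)$, which is positive. Dropping this term proves (14). ∎

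## 5. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* The mass is bounded in time, so the interval $[0,t_0]$ is negligible for large $T$. It suffices to prove the estimates for $\langle\cdot\rangle$ with some room to spare. Put $\epsilon=\varepsilon/10$. Constants may now depend on $\varepsilon$.

*(i), upper bound.* Apply Proposition 12 with $p=\frac14-\frac\epsilon2$, $l=J-1$, $L=1$ and $n=n_*$. Lemma 11(c) gives $\mathcal R\lesssim\nu^{1/2}$. Using Lemma 11(c) again for $j\ge J-1$, we get

$$\langle m_j\rangle\lesssim\nu^{1/2}N^{1/2+\epsilon}\qquad\text{for all }j\ge j_1.\tag{22}$$

*(i), lower bound.* Let $K=2^l$, so that $\varepsilon N\le l\le(1-\varepsilon)N$. Apply Proposition 12 with

$$p=\tfrac15,\qquad j=j_1,\qquad L=\lfloor\varepsilon N/2\rfloor,\qquad n=\lceil N^{1-5\epsilon}\rceil.$$

By Lemma 11(e), the left side of (14) is at least a constant times

$$N^{-3/5}\Big(\frac{N\nu}{\langle m_{j_1}\rangle+\nu^{1/2}\log N}+\langle m_{j_1}\rangle\Big)\gtrsim\nu^{1/2}N^{-1/10}.$$

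By (22) and Lemma 11(c), the second half of $\mathcal R$ is $O(\nu^{1/2}N^{-1/10-\epsilon})$. It can thus be absorbed, leaving

$$\langle m_l\rangle+\nu^{1/2}N^{5\epsilon}\gtrsim\nu^{1/2}N^{-1/10}n^{3/5}\ge\nu^{1/2}N^{1/2-3\epsilon}.$$

Since $\tau_K=m_l/\varpi$, this proves (i) for small $\nu$.

*(ii).* Let $I(t)$ be the inner integral in (ii), and let $w=\lceil\log(1/\varepsilon)\rceil+1$. Choose $\eta$ small in terms of $\varepsilon$, and fix $c\in\mathcal C(t)$.

If $l$ is good, Lemma 10 and $|c|\le R_0$ give $I\le\frac\varepsilon2\tau_K$. If $l$ is bad, then $m_l\le\delta_l/\eta$. For $|i-l|\le w$, either $i$ is bad and $m_i\le\delta_i/\eta$, or $i$ is good and $m_i\le2m_l$. In all cases

$$I\le\frac\varepsilon2\tau_K+C\sum_{|i-l|\le w}\delta_i.$$

Average over the core with weight $f(c)$, and then in time. Lemma 11(d) gives

$$\langle I\rangle\le\tfrac\varepsilon2\langle\tau_K\rangle+C\nu^{1/2}.$$

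By (i), the last term is at most $\frac\varepsilon4\langle\tau_K\rangle$ for small $\nu$.

*(iii).* Let $n=\lceil2\nu^{-3/4+\varepsilon}\rceil$. Sum Lemma 11(b), and use the moment bound for separations larger than $2^J$. This gives

$$\Big\langle\mathscr M^{-2}\iint_{|k-k'|>2^{-n}}ff'\Big\rangle\lesssim\nu^{3/2}(n+J)^2\lesssim\nu^{2\varepsilon}.$$

By Markov's inequality, the averaged quantity is less than $\varepsilon$ outside a set of times of measure $\varepsilon T/2$. At any such time, some disc of radius $2^{-n}$ contains mass at least $(1-\varepsilon)\mathscr M$. ∎

*Proof of Theorem 3.* Mass and energy are now constant, and we take $q=2$. The cutoff $\chi^K$ is a $K^{-2}$-Lipschitz function of $|k|^2$. Hence $W_{\chi^K}\lesssim K^{-3}|k-k'|\,|\xi+\xi'|^2$. Together with $W_{\chi^K}\lesssim1$, this gives $W_{\chi^K}\lesssim(|k|^2+|k'|^2)/K^2$. By (5) and the lower bound on $f_0$,

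$$\frac1T\int_0^TD(K)\,dt\lesssim\frac{K^4}T+\frac1{K^2}\qquad(K\ge1).$$

Take a power of two $K\asymp T^{1/6}$, and $n=\lceil2c_\varepsilon T^{1/6}\rceil$. For $t\ge\varepsilon T/2$ and large $T$, we have $|H|\le4^{-n}/C_1$. Summing (12), and using the energy for separations larger than $K$, we get

$$\frac1T\int_{\varepsilon T/2}^T\iint_{|k-k'|>2^{-n}}ff'\,dt\lesssim(n+\log K)^2\,T^{-1/3}\lesssim c_\varepsilon^2.$$

For small $c_\varepsilon$, Markov's inequality concludes the proof as above. ∎

## References

[1] C. Collot, H. Dietert and P. Germain. Stability and cascades for the Kolmogorov–Zakharov spectrum of wave turbulence. *Arch. Ration. Mech. Anal.* 248:7, 2024.

[2] Y. Deng and Z. Hani. Long time justification of wave turbulence theory. arXiv:2311.10082.

[3] S. Dyachenko, A. C. Newell, A. Pushkarev and V. E. Zakharov. Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schrödinger equation. *Physica D* 57:96–160, 1992.

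[4] M. Escobedo and J. J. L. Velázquez. Finite time blow-up and condensation for the bosonic Nordheim equation. *Invent. Math.* 200:761–847, 2015.

[5] M. Escobedo and J. J. L. Velázquez. On the theory of weak turbulence for the nonlinear Schrödinger equation. *Mem. Amer. Math. Soc.* 238(1124), 2015.

[6] G. Falkovich and N. Vladimirova. Cascades in nonlocal turbulence. arXiv:1411.3060.

[7] M. Gałka et al. Emergence of isotropy and dynamic scaling in 2D wave turbulence in a homogeneous Bose gas. *Phys. Rev. Lett.* 129:190402, 2022.

[8] P. Germain, A. D. Ionescu and M.-B. Tran. Optimal local well-posedness theory for the kinetic wave equation. *J. Funct. Anal.* 279:108570, 2020.

[9] K. Hasselmann. On the non-linear energy transfer in a gravity-wave spectrum. Part 1. *J. Fluid Mech.* 12:481–500, 1962.

[10] J. Laurie, S. Thalabard and S. Nazarenko. Dynamical cooling driven by self-similar fronts in the 2D nonlinear Schrödinger model. arXiv:2605.06396.

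[11] S. Luo and J.-G. Liu. Condensation and non-condensation in the quasilinear 4-wave kinetic equation. arXiv:2610.25207.

[12] V. M. Malkin. Kolmogorov and nonstationary spectra of optical turbulence. *Phys. Rev. Lett.* 76:4524, 1996.

[13] A. Menegaki. $L^2$-stability near equilibrium for the 4 waves kinetic equation. arXiv:2210.11189.

[14] J. Moser. A Harnack inequality for parabolic differential equations. *Comm. Pure Appl. Math.* 17:101–134, 1964.

[15] S. Nazarenko. *Wave Turbulence*. Lecture Notes in Physics 825, Springer, 2011.

[16] B. Simon. Semiclassical analysis of low lying eigenvalues I. *Ann. Inst. H. Poincaré A* 38:295–308, 1983.

[17] G. Staffilani and M.-B. Tran. Condensation and non-condensation times for 4-wave kinetic equations. arXiv:2407.18533.

[18] G. Staffilani and M.-B. Tran. Formation of condensations for non-radial solutions to 3-wave kinetic equations. arXiv:2503.17066.

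[19] J. Wang. Global stability of the Kolmogorov–Zakharov spectrum for the wave kinetic equation. arXiv:2610.34359.

[20] V. E. Zakharov, V. S. L'vov and G. Falkovich. *Kolmogorov Spectra of Turbulence I*. Springer, 1992.

[21] Y. Zhu, J. Laurie, G. Krstulovic and S. Nazarenko. Energy cascade spectrum in wave turbulence of a two-dimensional quantum fluid. arXiv:2611.33944.
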